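\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prob}[dfn]{Problem}
\newcommand\C{\mathbb{C}} \newcommand\Z{\mathbb{Z}} \newcommand\Q{\mathbb{Q}}
\newcommand\A{\mathcal{A}} \newcommand\B{\mathcal{B}} \newcommand\F{\mathcal{F}}
\newcommand\Oo{\mathcal{O}} \newcommand\T{\mathcal{T}} \newcommand\W{\mathcal{W}}
\newcommand\KK{\mathcal{K}} \newcommand\g{\mathfrak{g}}
\newcommand\nc{\mathrm{nc}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

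\title[Quantization of birational symplectomorphisms of tori]{Quantization of birational symplectomorphisms of tori and the $q$-difference Noether problem for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every birational symplectomorphism between algebraic tori with log-canonical Poisson brackets lifts to an isomorphism of the corresponding quantum Weyl fields, with $q=e^\hbar$. The lift is canonical and respects composition. This establishes, in every dimension and over $\C((\hbar))$, a conjecture of Kontsevich \cite{Ko}. We also prove that for any finite group of monomial automorphisms, the $q$-difference Noether problem of Futorny and Hartwig \cite{FH} has a positive solution for generic $q$ if and only if its commutative Poisson analogue has one. The proofs combine Fedosov quantization with the minimal model program.
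\end{abstract}

\maketitle

\section{Introduction}

Many noncommutative domains of Lie theory are deformations of commutative ones. Such a domain has a skew field of fractions, its commutative limit has a Poisson field of fractions, and one expects the two to carry the same birational information. For instance, by the work of Gelfand and Kirillov \cite{GK}, Premet \cite{Pr} and Gavrish \cite{Ga}, the Gelfand-Kirillov conjecture holds for a reductive Lie algebra exactly when its Poisson analogue does.

One can pass from skew fields to commutative fields by reduction modulo $p$, or by specialization to roots of unity, see \cite{Pr,Ti}. The opposite direction is harder. A birational change of Poisson coordinates can be quantized as a power series in $\hbar$, but there is no evident reason why the series should sum to a noncommutative rational function. Isomorphisms of quantum skew fields have therefore mostly been found one at a time, by calculation, as in \cite{AD,FH,Ha,Fr}.

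In this paper we remove this difficulty for quantum Weyl fields. Let $S=(s_{ij})$ be a nondegenerate skew-symmetric complex $2n\times 2n$ matrix, and put $s(m,m')=m^tSm'$ for $m,m'\in M=\Z^{2n}$. Let $K_S$ be the field $\C(x_1,\ldots,x_{2n})$ with the \emph{log-canonical} Poisson bracket $\{x_i,x_j\}=s_{ij}x_ix_j$. Let $Q_S$ be the skew field of fractions of the $\C((\hbar))$-algebra with basis $\{x^m\}_{m\in M}$ and product
\begin{equation}\label{eq:moyal}
x^m\star x^{m'}=e^{\hbar s(m,m')/2}x^{m+m'}.
\end{equation}
Thus $x_i\star x_j=q^{s_{ij}}x_j\star x_i$ with $q=e^\hbar$. The $\hbar$-adic valuation of $Q_S$ has residue field $K_S$. A Poisson isomorphism is called \emph{monomial} if it has the form $x^m\mapsto\chi(m)x^{gm}$, with $g\in GL(M)$ and $\chi$ a character of $M$.

Kontsevich \cite{Ko} conjectured that the group $\Aut(K_S)$ of Poisson automorphisms of $K_S$ admits a homomorphism to the group of outer automorphisms of the quantum Weyl field, whose limit at $q=1$ is the identity. We prove this for $q=e^\hbar$, and without dividing by inner automorphisms.

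\begin{thmI}
To every Poisson isomorphism $\phi:K_{S'}\to K_S$ over $\C$ one can assign a $\C((\hbar))$-algebra isomorphism $\widehat\phi:Q_{S'}\to Q_S$ in such a way that
\begin{enumerate}[{\rm (a)}]
\item $\widehat\phi$ preserves the $\hbar$-adic valuations and induces $\phi$ on the residue fields;
\item $\widehat{\phi\circ\psi}=\widehat\phi\circ\widehat\psi$;
\item if $\phi$ is monomial, then $\widehat\phi$ is given by the same formula as $\phi$.
\end{enumerate}
In particular $\Aut(K_S)$ embeds in $\Aut(Q_S)$ and in $\Out(Q_S)$.
\end{thmI}

The closest earlier results are the following. Fock and Goncharov \cite{FG} quantized cluster transformations by means of the quantum dilogarithm. For $n=1$, Blanc \cite{Bl} found generators of $\Aut(K_S)$, and Rains \cite{Ra} developed the birational geometry of noncommutative surfaces. For polynomial symplectomorphisms of affine space, Dodd \cite{Do} constructed Morita autoequivalences of the Weyl algebra. Our proof uses neither generators nor formulas.

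Now let $S$ be integral and $\nu\in\C^\times$, and put $q=\nu^2$. Replacing $e^{\hbar/2}$ by $\nu$ in \eqref{eq:moyal} gives a quantum torus over $\C$. Its skew field of fractions $\F_{\nu,S}$ is a quantum Weyl field in the sense of \cite{FH}. A finite group $G$ of monomial Poisson automorphisms of $K_S$ acts on $\F_{\nu,S}$ by the same formulas. The \emph{$q$-difference Noether problem} for $G$ reads:

\begin{prob}
Is $\F_{\nu,S}^G$ isomorphic to $\F_{\nu,S'}$ for some matrix $S'$ of the same kind?
\end{prob}

Futorny and Hartwig \cite{FH} posed and solved this problem for the classical Weyl groups, and deduced the quantum Gelfand-Kirillov conjecture for $\mathfrak{gl}_N$. Further cases are due to Hartwig \cite{Ha} and, for $n=1$, to Fryer \cite{Fr}. We show that for every $G$ the problem is equivalent to a commutative one.

\begin{thmII}
Let $S,S'$ be nondegenerate skew-symmetric integer $2n\times2n$ matrices, and let $G$ be a finite group of monomial Poisson automorphisms of $K_S$. The following are equivalent:
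\begin{enumerate}[{\rm (a)}]
\item $K_S^G\simeq K_{S'}$ as Poisson fields over $\C$;
\item $\F_{\nu,S}^G\simeq\F_{\nu,S'}$ as $\C$-algebras for all $\nu$, except possibly the roots of unity and finitely many other algebraic numbers;
\item $\F_{\nu,S}^G\simeq\F_{\nu,S'}$ as $\C$-algebras for some transcendental $\nu$.
\end{enumerate}
\end{thmII}

Theorem I also gives an embedding of abstract groups $\Aut(K_S)\to\Out(\F_{\nu,S})$ for each transcendental $\nu$ (Corollary~\ref{cor:transc}). We do not prove that the coefficients of $\widehat\phi$ are algebraic functions of $q$, and we do not construct such an embedding for algebraic $\nu$.

The proof runs as follows. Each system of log-canonical coordinates gives a toric variety. Any two of these are joined by a chain of extractions, flops and contractions along which the Poisson structure stays log symplectic. The varieties in the chain are singular, but they are orbifolds outside codimension $4$, and this suffices to give each of them a canonical quantization (Section~\ref{sec:models}). These quantizations agree at each step (Section~\ref{sec:reduction}). A dimension count then shows that each set of quantum coordinates is rational in the other (Section~\ref{sec:proofI}).

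The construction in Section~\ref{sec:fedosov} is Fedosov's \cite{Fe}, in the Lie algebroid form of Nest and Tsygan \cite{NT}, and the way we glue it is modelled on \cite{PS,BK}. The use of terminalizations and depth to control deformations of singular symplectic varieties comes from Namikawa \cite{Na} and Losev \cite{Lo}. The factorization into flops follows Kawamata \cite{Kaw}.

\section{Preliminaries}

\subsection{Notation}
Varieties are over $\C$. Sheaves and cohomology are taken in the analytic topology. An open subset is \emph{big} if its complement is a closed analytic subset of codimension $\ge2$. A \emph{general} point of a variety is a point of a suitable dense Zariski open subset. We use the terminology of \cite{KM}, and write snc for simple normal crossing. For an Ore domain $A$ over $\Q$ and a finite group $G$ acting on it, $\Frac(A)^G=\Frac(A^G)$.

\subsection{Facts from birational geometry}
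We use the following known results.
\begin{enumerate}[(F1)]
\item If $\F$ is a Cohen-Macaulay sheaf with full support on a normal complex space $X$, and $A$ is a closed analytic subset of codimension $\ge r$, then $H^i(X,\F)=H^i(X\setminus A,\F)$ for $i\le r-2$ \cite{Sc}.
\item Let $(X,D)$ be dlt with $D$ reduced. Then $X$ has rational singularities, $\Oo(B)$ is Cohen-Macaulay for each $\Q$-Cartier Weil divisor $B$, and the components of $D$ are normal \cite[5.22, 5.25, 5.52]{KM}. If $K_X+D$ is Cartier, then $(X,D)$ is snc at the points of $D$ of codimension $\le 2$ in $X$. (At a plt point of index $m$ the different has coefficient $1-1/m$, which must be an integer.)
\item Let $(X,\Delta)$ be projective, $\Q$-factorial and dlt. If $X\to Y$ is a birational morphism to a normal projective variety and $K_X+\Delta\sim E$ with $E\ge0$ exceptional, then the minimal model program (MMP) over $Y$ with scaling of an ample divisor terminates and contracts all of $E$ \cite[Thm.~1.8]{Bi}. If $(X,\Delta)$ has a good minimal model, then the MMP with scaling of an ample divisor terminates \cite[Cor.~2.9]{HX}.
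\item Regular differential forms on the smooth locus of a klt variety extend to any resolution. A klt variety has quotient singularities outside a Zariski closed subset of codimension $\ge3$ \cite[Thm.~1.4, Prop.~9.3]{GKKP}.
\end{enumerate}
In particular, if $Y$ is a projective rational variety with rational singularities and $A\subset Y$ is Zariski closed, then
\begin{equation}\label{eq:vanish}
H^i(Y\setminus A,\Oo)=0\qquad\text{for }0<i\le\operatorname{codim}A-2.
\end{equation}

\subsection{Fedosov forms}\label{sec:fedosov}
Let $U$ be a complex manifold with a normal crossing divisor $D$. Put $\T=T_U(-\log D)$ and $\Omega^p=\Omega^p_U(\log D)$. Let $\omega\in\Omega^2(U)$ be \emph{log symplectic}, that is, closed and nondegenerate on $\T$. Connections are allowed to have logarithmic poles along $D$.

The Weyl bundle $\W=\prod_{i,j\ge0}\hbar^j\operatorname{Sym}^i\T^*$ carries the fibrewise Moyal product. Give the $(i,j)$ term degree $i+2j$. Then $\g=\hbar^{-1}\W=\prod_{k\ge-2}\g_k$ is a bundle of graded Lie algebras, with $\g_0=\mathfrak{sp}(\T)\oplus\Oo$. Let $\delta$ be the Koszul differential on $\Omega^\bullet\otimes\g$. It is exact in positive form degree, with the usual $\Oo$-linear homotopy $\delta^{-1}$, and $\delta=-\ad\tau$ for a unique $\tau\in\Omega^1\otimes\g_{-1}$.

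Let $c=\sum c_EE$ be a $\Q$-divisor with no component in $D$. Only $c=0$ is needed for Theorem I.

\begin{dfn}
A \emph{$c$-form} on $U$ is a $\g$-valued connection
\[F=\tau+\nabla+\eta+A_1+A_2+\cdots,\qquad A_k\in\Omega^1\otimes\g_k,\]
whose curvature equals the central form $\frac12[\tau,\tau]=\pm\omega/\hbar$. Here $\nabla$ is a connection on $\T$ preserving $\omega$. The scalar $1$-form $\eta$ differs locally from $\sum c_E\,d\log e_E$ by a section of $\Omega^1$, where $e_E$ is an equation of $E$. A \emph{morphism} $F\to F'$ is a section $g$ of $\exp(\g_{\ge1})$ with $gFg^{-1}=F'$.
\end{dfn}

Let $\A_F\subset\W$ be the sheaf of algebras of flat sections. The \emph{symbol} of a section of $\W$ is its component in $\Oo[[\hbar]]$.

\begin{lem}\label{lem:fedosov}
\begin{enumerate}[{\rm (i)}]
\item If $\T$ has a connection and a multiple of $c$ is principal, then a $c$-form exists.
\item Any two $c$-forms on $U$ are joined by a morphism. It can be chosen invariant under any group of symmetries of both.
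\item The symbol identifies $\A_F$ with $\Oo[[\hbar]]$, with a product deforming the Poisson algebra $\Oo$. For each union $D'$ of components of $D$, the subsheaf $\Oo(-D')[[\hbar]]$ is an ideal $\A_F(-D')$. Morphisms induce isomorphisms of algebras which preserve these ideals and are the identity modulo $\hbar$.
\item $\Aut(F)=1+\hbar\A_F(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Subtract half the torsion from the given connection, and define $\nabla'$ by
$\omega(\nabla'_ab,e)=\omega(\nabla_ab,e)+\frac13(\nabla_a\omega)(b,e)+\frac13(\nabla_b\omega)(a,e)$.
This connection is torsion free and symplectic. Choose $\eta$ closed. The curvature of $\tau+\nabla'+\eta$ is correct in negative degrees. If the first error $\Theta_k$ has degree $k\ge0$, the Bianchi identity gives $\delta\Theta_k=0$, and adding $A_{k+1}=\delta^{-1}\Theta_k$ removes it.

(ii) The difference $F'-F$ is a section of $\Omega^1\otimes\g_{\ge0}$. Let $B_k$ be its lowest term. Equality of the curvatures in degree $k-1$ gives $\delta B_k=0$, and conjugating $F$ by $\exp(\delta^{-1}B_k)$ removes $B_k$. This process converges and involves no choices.

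(iii) The flat section with symbol $u$ is the unique solution of $w=u+\delta^{-1}([F,w]+\delta w)$, as in \cite{Fe}. The recursion preserves $\Oo(-D')\W$, since $\nabla$ is logarithmic and $\eta$ is central. Thus $\A_F(-D')=\A_F\cap\Oo(-D')\W$. Morphisms act on $\W$ by $\Oo$-linear automorphisms which are the identity modulo terms of higher degree.

(iv) The element $e^b$ fixes $F$ if and only if $b$ is flat. A flat section of $\g_{\ge1}$ has its symbol in $\hbar\Oo[[\hbar]]$, so these sections form $\hbar\A_F$.
\end{proof}

Suppose that $\T$ has a frame of commuting vector fields in which $\omega$ is constant. Then $\tau+d$ is a $0$-form, which we call the \emph{flat form}. Its algebra is $\Oo[[\hbar]]$ with the Moyal product for that frame. This applies to Darboux charts. It also applies to smooth toric varieties with the frame $x_i\partial/\partial x_i$, where it gives \eqref{eq:moyal}. Adding a closed scalar form $\eta$ to $F$ changes $c$ but does not change $\A_F$.

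\subsection{Quantizations}
A \emph{$c$-quantization} of $U$ consists of $c$-forms $F_a$ on the members of an open cover, and morphisms $g_{ab}:F_b\to F_a$ satisfying the cocycle condition. Isomorphisms of $c$-quantizations are defined in the evident way. The algebras $\A_{F_a}$ glue to a sheaf $\A$, and we use the same letter for the quantization. Its automorphism group is $1+\hbar\A(U)$.

Let $U$ be a big open subset of a normal complex space $X$. We call $\A$ \emph{regular at} $x\in X$ if $x$ has a neighbourhood $W$ such that $\A|_{W\cap U}$ is isomorphic to a quantization given by a single form. Where $\A$ is regular, the direct images of $\A$ and $\A(-D')$ are locally $\Oo_X[[\hbar]]$ and $\Oo_X(-D')[[\hbar]]$, by normality. We keep the same names for them.

\begin{lem}\label{lem:glue}
\begin{enumerate}[{\rm (i)}]
\item If $H^2(X,\Oo)=0$ and each point of $X$ has a neighbourhood $W$ with a $c$-form on $W\cap U$, then there is a $c$-quantization regular on $X$.
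\item If $H^1(X,\Oo)=0$, then any two $c$-quantizations regular on $X$ are isomorphic.
\item If $\A$ is regular on $X$ and $H^1(X,\Oo(-D'))=0$, then every global section of $\Oo(-D')$ lifts to $\A(-D')$. The case $D'=0$ is included.
\end{enumerate}
\end{lem}

\begin{proof}
Use a sufficiently fine Stein cover of $X$. For (i), choose morphisms $g_{ab}=g_{ba}^{-1}$ by Lemma~\ref{lem:fedosov}(ii). If $g_{ab}g_{be}g_{ea}=1+\hbar^k\gamma_{abe}+\cdots$, then $\gamma$ is a \v Cech cocycle with values in $\Oo_X$. It is a coboundary, so it can be removed by multiplying the $g_{ab}$ by automorphisms congruent to $1$ modulo $\hbar^k$. These corrections converge. Part (ii) is the same argument one degree lower. For (iii), lift successively modulo the powers of $\hbar$.
\end{proof}

\section{Log symplectic models}\label{sec:models}

Let $K$ be a Poisson field isomorphic to some $K_S$, and let $\omega$ be the $2$-form inverse to the bracket. For a prime divisor $P$ on a normal variety with function field $K$, put $a(P)=1+\ord_P(\omega^n)$. Since $\omega$ is a linear combination of the forms $d\log x_i\wedge d\log x_j$, it has at most a logarithmic pole at $P$, and $a(P)\ge0$. Call $P$ \emph{symplectic} if $a(P)=0$, or if $a(P)=1$ and $\omega$ has no pole at $P$.

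A normal projective variety $Y$ with function field $K$ is \emph{admissible} if all its prime divisors are symplectic. Then $D_Y=-\dv(\omega^n)$ is reduced, $K_Y+D_Y\sim0$, and $a$ is the log discrepancy function of $(Y,D_Y)$. The form $\omega$ is log symplectic on the normal crossing locus $Y^\nc$ of this pair, which is big.

\begin{dfn}
A \emph{model} is an admissible $\Q$-factorial variety $X$ such that $(X,D_X)$ is dlt. It is \emph{terminal} if $X\setminus X^\nc$ has codimension $\ge3$.
\end{dfn}

\subsection{The canonical quantization of a model}

\begin{prp}\label{prp:codim4}
A model $X$ has a Zariski open subset $X^\circ\supset X^\nc$, with complement of codimension $\ge4$, each point of which has a neighbourhood $W$ such that $\T$ has a connection on $W\cap X^\nc$.
\end{prp}

We defer the proof to the Appendix. By \eqref{eq:vanish}, $H^1(X^\circ,\Oo)=H^2(X^\circ,\Oo)=0$. As $X$ is $\Q$-factorial, Lemmas~\ref{lem:fedosov} and~\ref{lem:glue} give:

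\begin{cor}\label{cor:canonical}
For each model $X$ and each $c$ there is a $c$-quantization $\A_{X,c}$ of $X^\nc$ which is regular on $X^\circ$. It is unique up to isomorphism.
\end{cor}

\subsection{Construction of models}

\begin{lem}\label{lem:contract}
Let $Z\to Y$ be a birational morphism of normal projective varieties with function field $K$, with $Z$ smooth. Let $B$ be the sum of the prime divisors of $Z$ with $a=0$. Let $N$ be a reduced divisor, exceptional over $Y$, which contains every non-symplectic prime divisor of $Z$ and no component of $B$. Assume that $B+N$ is snc. Then there is a model $X$ with a morphism $X\to Y$ such that $Z\setminus N$ is a big open subset of $X$ meeting every log canonical (lc) centre of $(X,D_X)$.
\end{lem}

\begin{proof}
We have $K_Z+B+N\sim E:=\sum_{P\subset N}a(P)P$, and $E$ has support $N$. Run the MMP for $(Z,B+N)$ over $Y$, using (F3). The curves contracted at each step lie in the transform of $E$, so $Z\setminus N$ is untouched, and in the end all of $N$ is contracted. The result is a model. For every divisor $P$ over $Z$, the number $a(P)$ is the sum of $\ord_PE$ and the log discrepancy of $P$ for $(Z,B+N)$. Hence if $a(P)=0$, the centre of $P$ is not contained in $N$.
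\end{proof}

\begin{prp}\label{prp:common}
Let $Y,Y'$ be admissible. There are models $X,X'$, with $X$ terminal, and birational morphisms $X\to Y$ and $X'\to Y'$, such that $X$ and $X'$ share a big open subset meeting all lc centres of both.
\end{prp}

\begin{proof}
Take a common log resolution $Z$ of $Y$ and $Y'$, and let $N$ be the sum of its non-symplectic divisors. Lemma~\ref{lem:contract} gives a model $X_0\to Y$ containing $V=Z\setminus N$.

The variety $X_0\setminus D_{X_0}$ is klt, so the set $\mathcal P$ of exceptional divisors over it with $a=1$ is finite \cite[2.36]{KM}. These divisors are symplectic by (F4), and their centres do not meet $V$. Choose a smooth projective $Z'$ dominating $Z$ and $X_0$, isomorphic to $Z$ over $V$, on which the divisors of $\mathcal P$ appear, and such that $Z'\setminus V$ is a divisor whose union with the transform of $B$ is snc. Let $N'$ be the sum of the components of $Z'\setminus V$ not in $\mathcal P$. None of them has $a=0$, and they are exceptional over $X_0$ and over $Y'$. Lemma~\ref{lem:contract} gives models $g:X\to X_0$ and $X'\to Y'$ sharing $Z'\setminus N'$.

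The morphism $g$ extracts exactly $\mathcal P$. Hence $g^*D_{X_0}=D_X$, and $X\setminus D_X=g^{-1}(X_0\setminus D_{X_0})$ has terminal singularities, so it is smooth in codimension $2$. Together with (F2) this shows that the model $X$ is terminal.
\end{proof}

\section{Reduction via flops and contractions}\label{sec:reduction}

\subsection{Flops}
The group $H^1(\Oo)$ of a big open subset is usually nonzero, so Lemma~\ref{lem:glue}(ii) does not compare $X$ and $X'$ directly. We compare them one flop at a time, on the base of the flop.

\begin{prp}\label{prp:flop}
Let $X,X'$ be models sharing a big open subset which meets all lc centres of both. Then $\A_{X,c}\simeq\A_{X',c}$ on a common big open subset.
\end{prp}

\begin{proof}
Let $H'$ be a general very ample divisor on $X'$, and let $H$ be its transform on $X$. Neither contains an lc centre, so $(X,D_X+\epsilon H)$ and $(X',D_{X'}+\epsilon H')$ are dlt for small rational $\epsilon>0$. The second pair has ample log canonical class, so it is a good minimal model of the first. By (F3), an MMP for the first pair terminates. Since $H$ moves without fixed components, all the steps are flips. The last variety has a small morphism to the ample model $X'$, and this is an isomorphism because $X'$ is $\Q$-factorial. All the intermediate varieties are models.

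We may therefore assume that $X\to\bar X\leftarrow X'$ is a single flip. The contracted ray is also negative for a klt pair on $X$, so $\bar X$ has rational singularities by relative Kawamata-Viehweg vanishing. The exceptional loci have codimension $\ge2$ and positive dimensional fibres. Thus their images, together with those of $X\setminus X^\circ$ and $X'\setminus X'^\circ$, form a closed set $A\subset\bar X$ of codimension $\ge3$. Both quantizations are regular on $\bar X\setminus A$. Now apply \eqref{eq:vanish} and Lemma~\ref{lem:glue}(ii).
\end{proof}

\subsection{Contractions}
The next lemma is needed only for Theorem II, and is proved in the Appendix. Let $\mu_m\subset SL_2(\C)$ be cyclic of order $m$. Let $E_1,\ldots,E_{m-1}$ be the chain of exceptional curves on the minimal resolution $\Sigma_m$ of $\C^2/\mu_m$.

\begin{lem}\label{lem:mckay}
Put $c_j=j(m-j)/2m$ and $c=\sum c_jE_j$. There is a $c$-quantization of $\Sigma_m$ whose restriction to $(\C^2\setminus0)/\mu_m$ is isomorphic to the one given by the flat form of $\C^2$.
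\end{lem}

Let $f:X\to Y$ be a birational morphism from a model to an admissible variety with rational singularities. Call $c$ \emph{adapted to $f$} if every component $Z$ of $Y\setminus Y^\nc$ of codimension $2$ has the following property. Near a general point of $Z$, the divisor $D_Y$ is empty, $Y$ is symplectically isomorphic to an open subset of $\C^2/\mu_m\times\C^{2n-2}$, the map $f$ is the resolution by $\Sigma_m\times\C^{2n-2}$, and $c$ is as in Lemma~\ref{lem:mckay}. If $Y$ is a terminal model, every $c$ is adapted.

\begin{prp}\label{prp:contraction}
Let $c$ be adapted to $f$, and let $\B$ be an $f_*c$-quantization of $Y^\nc$ which is regular outside a Zariski closed subset of $Y$ of codimension $\ge3$. Then $\A_{X,c}\simeq\B$ on a big open subset of $Y$.
\end{prp}

\begin{proof}
Let $U\subset Y^\nc$ be the big open subset over which $f$ is an isomorphism, and regard $\A=\A_{X,c}$ as a quantization of $U$. By \eqref{eq:vanish} and Lemma~\ref{lem:glue}(ii), it is enough to prove that $\A$ is regular at a general point $y$ of each component $Z$ of $Y\setminus U$ of codimension $2$. Let $W$ be a small Stein neighbourhood of $y$ and $\widetilde W=f^{-1}(W)$. Since $X$ and $Y$ have rational singularities, $H^1(\widetilde W,\Oo)=0$.

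Suppose that $y\notin Y^\nc$. By Lemma~\ref{lem:glue}(ii), $\A|_{\widetilde W}$ is isomorphic to the product of the quantization of Lemma~\ref{lem:mckay} with the flat form of $\C^{2n-2}$. So $\A$ is regular at $y$.

Suppose now that $y\in Y^\nc$. Take for $W$ a polydisc with coordinates $z_i$ such that $W\setminus U=\{z_1=z_2=0\}$ and $D_Y\subset\{z_1z_2=0\}$. Choose an $f_*c$-form $F$ on $W$. The sets $W_i=\{z_i\ne0\}$, $i=1,2$, are Stein, so $\A\simeq F$ on each of them. Write the transition automorphism as
\[g=1+\hbar^k\gamma+\cdots,\qquad\gamma\in\Oo(W_1\cap W_2),\quad k\ge1.\]
We claim that $\gamma$ lies in the $\Oo(W)$-module $L=\Oo(W_1)+\Oo(W_2)$. Granting this, we can increase $k$ by changing the two trivializations. In the limit $g=1$, as required.

By (F1), $H^1(\widetilde W\cap X^\circ,\Oo)=0$. So any $u\in\Oo(W)$ lifts to a section of $\A$ on $\widetilde W\cap X^\circ$. In the two trivializations this section is given by $b_i\in\Oo(W_i)[[\hbar]]$, with
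\begin{equation}\label{eq:transition}
b_1=gb_2g^{-1}=b_2+\hbar^{k+1}\{\gamma,u\}+O(\hbar^{k+2}).
\end{equation}
Hence $\{\gamma,u\}\in L$.

Next let $t\in\{z_1,z_2\}$ define a branch of $D_Y$, and let $D'\subset\widetilde W$ be its strict transform. By (F2), $D'$ is normal, so all functions on it come from $\{t=0\}$. Thus $\Oo(\widetilde W)\to\Oo(D')$ is onto and $H^1(\widetilde W,\Oo(-D'))=0$. By (F1) and (F2) the same vanishing holds on $\widetilde W\cap X^\circ$. So $t$ lifts to a section of $\A(-D')$. For this lift $b_i\in t\Oo(W_i)[[\hbar]]$, and \eqref{eq:transition} gives $t^{-1}\{\gamma,t\}\in L$.

Since $\omega$ is nondegenerate on $\T$, the vector fields $\{\cdot,u\}$ and $t^{-1}\{\cdot,t\}$ generate the $\Oo(W)$-module $\T(W)$. In particular $z_1\,\partial\gamma/\partial z_1\in L$. Now $L$ consists of the functions whose Laurent series has no term with negative exponents in both $z_1$ and $z_2$. Therefore $\gamma\in L$.
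\end{proof}

\section{Proof of Kontsevich's conjecture}\label{sec:proofI}

\subsection{Toric quotients}
We treat the situations of Theorems I and II together. Suppose given a Poisson isomorphism $K\simeq K_S^G$, where $G$ is a finite monomial group, possibly trivial, acting faithfully on $M$. Choose a smooth projective toric compactification $\bar T$ of the torus $T=\operatorname{Spec}\C[M]$ to which the action of $G$ extends \cite{CHS}. We call $Y=\bar T/G$ a \emph{toric quotient}. It has rational singularities.

\begin{lem}\label{lem:inertia}
Let $Z\subset\bar T$ be an irreducible subvariety of codimension $\le2$ whose pointwise stabilizer $\Gamma\subset G$ is nontrivial. Then $Z$ has codimension $2$ and meets $T$, and $\Gamma$ is cyclic.
\end{lem}

\begin{proof}
At a general $z\in Z$, the group $\Gamma$ acts faithfully and symplectically on $\T_z=\operatorname{Hom}(M,\C)$. The fixed subspace is therefore proper and of even dimension, so its dimension is at most $2n-2$. Its image in $T_z\bar T$ contains $T_zZ$, so $\dim Z=2n-2$. If $z\notin T$, the sum of the rays of the boundary divisors through $z$ is a nonzero fixed vector with zero image, which is impossible. Finally, $\Gamma$ acts faithfully and with determinant one on a lattice of rank $2$, so it is cyclic.
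\end{proof}

It follows that $Y$ is admissible, and that $Y^\nc$ contains the points of $D_Y$ of codimension $\le2$ in $Y$. The flat form of $\bar T$ descends to a single form on $Y^\nc$. Its algebra is $\B=\Oo_Y[[\hbar]]$ with the Moyal product.

Every $\Q$-divisor $b$ on $Y\setminus D_Y=T/G$ equals $\frac1r\dv\varphi$ for some rational function $\varphi$. Adding $\frac1rd\log\varphi$ to the flat form, we may thus regard $\B$ as a $b$-quantization, regular on all of $Y$, for any $b$.

Put $\KK=\varinjlim\B(U)[\hbar^{-1}]$, where $U$ runs over the dense Zariski open subsets of $Y$. The \emph{leading symbol} $\bar w$ of a nonzero $w\in\KK$ is the coefficient of the lowest power of $\hbar$. An element whose leading symbol is a rational function is invertible. Hence $\KK$ contains the skew field $Q:=Q_S^G$.

\subsection{Rationality of the change of coordinates}
Let $Y,Y'$ be two toric quotients with function field $K$, with associated objects $\B,\KK,Q$ and $\B',\KK',Q'$. Let $f:X\to Y$ and $f':X'\to Y'$ be as in Proposition~\ref{prp:common}, and let $c$ be adapted to both $f$ and $f'$. Propositions~\ref{prp:flop} and~\ref{prp:contraction} give isomorphisms
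\[\B'\simeq\A_{X',c}\simeq\A_{X,c}\simeq\B\]
on big open subsets of $Y'$, $X$ and $Y$ respectively. They induce a ring isomorphism $\theta:\KK'\to\KK$ which preserves orders in $\hbar$ and leading symbols.

\begin{prp}\label{prp:rational}
$\theta(Q')=Q$.
\end{prp}

\begin{proof}
Put $\A=\A_{X,c}$, and let $V\subset X^\nc$ be a big open subset on which $\A\simeq\A_{X',c}$. For an affine open $W\subset Y$, consider the restriction map
\begin{equation}\label{eq:extend}
\A(f^{-1}W\cap X^\circ)\longrightarrow\B(W)=\Oo(W)[[\hbar]].
\end{equation}
It is onto modulo $\hbar$, by (F1) and Lemma~\ref{lem:glue}(iii). Its source is $\hbar$-adically complete, so it is onto. Thus sections of $\B$ on $W$ extend to sections of $\A$ on $f^{-1}W\cap V$, and the same holds for $\B'$ and $f'$.

Let $p$ be an algebraic regular function on $Y'\setminus D_{Y'}$, and put $z=\theta(p)$. Such $p$ generate $Q'$ as a skew field over $\C((\hbar))$. We shall prove that $z\in Q$. The argument is symmetric in $Y$ and $Y'$, so this suffices.

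Choose effective ample Cartier divisors $H$ and $H'$ with supports $D_Y$ and $D_{Y'}$, such that $p\in H^0(Y',H')$. Let $B$ be the transform of $f'^*H'$ on $X$, and put
\[R_d=H^0(Y,dH)\otimes_\C\C((\hbar))\subset Q.\]
We claim that
\begin{equation}\label{eq:poles}
\bar w\in H^0(X,B+d\,f^*H)\qquad\text{for all nonzero }w\in R_d+zR_d.
\end{equation}
Let $e,e'$ be equations of $H,H'$ on affine open subsets $W\subset Y$ and $W'\subset Y'$. The Moyal product involves only logarithmic derivatives, and these do not increase the order of a pole along the boundary. Hence $r\star e^d\in\B(W)$ for $r\in H^0(Y,dH)$, where $e^d$ is the ordinary power. Likewise $e'$ and $e'\star p$ lie in $\B'(W')$. By \eqref{eq:extend}, $\theta(e')\star w\star e^d$ is a section of $\A$ on $f^{-1}W\cap f'^{-1}W'\cap V$, divided by a power of $\hbar$. Its leading symbol $e'\bar we^d$ is therefore holomorphic there. These open sets cover $V$, which is big in $X$. This proves \eqref{eq:poles}.

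A subspace of $\KK$ of finite dimension $r$ over $\C((\hbar))$ has a basis whose $r$ leading symbols are linearly independent over $\C$, because $\C[[\hbar]]$ is complete. The sheaf $f_*\Oo(B)$ is coherent of rank one. So with $\kappa=H^{2n}/(2n)!$ we get
\[\dim(R_d+zR_d)\le h^0\big(Y,f_*\Oo(B)\otimes\Oo(dH)\big)=\kappa d^{2n}+O(d^{2n-1}).\]
On the other hand $\dim R_d=\kappa d^{2n}+O(d^{2n-1})$. For large $d$ there are thus $r_1,r_2\in R_d$, not both zero, with $zr_1=r_2$. Then $r_1\ne0$ and $z=r_2r_1^{-1}\in Q$.
\end{proof}

\subsection{Proof of Theorem I}
Take $c=0$ and write $\A_X=\A_{X,0}$. For terminal models, write $X_1\preceq X_2$ if every prime divisor of $X_1$ appears on $X_2$. By Proposition~\ref{prp:common} this preorder is directed.

Let $X_1\preceq X_2$. Apply Proposition~\ref{prp:common} to $Y=X_1$ and $Y'=X_2$, and then Propositions~\ref{prp:flop} and~\ref{prp:contraction}. We obtain an isomorphism $\A_{X_1}\simeq\A_{X_2}$ on a big open subset of $X_1$. On such a subset the only sections of $\A_{X_1}$ are the constants $\C[[\hbar]]$. So the isomorphism is unique up to a central factor, and the induced isomorphism of sheaves of algebras is unique. In particular these isomorphisms are transitive. They identify the rings $\varinjlim_U\A_X(U)[\hbar^{-1}]$, for all terminal models $X$, with a single ring $\KK(K)$. By transport of structure, $\KK(K)$ is functorial for Poisson isomorphisms.

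A Poisson isomorphism $K\simeq K_S$ makes each smooth projective toric compactification $\bar T$ a terminal model of $K$, and $\A_{\bar T}$ is given by the flat form. This gives an embedding $Q_S\to\KK(K)$. It does not depend on the fan, because the flat forms for a fan and for a refinement agree on a big open subset of the coarser variety. By Proposition~\ref{prp:rational}, applied with trivial groups, its image $Q(K)$ does not depend on $S$ or on the isomorphism $K\simeq K_S$.

Thus $K\mapsto Q(K)$ is a functor with $Q(K_S)=Q_S$, and we put $\widehat\phi=Q(\phi)$. This gives (b). All our identifications are the identity modulo $\hbar$, which gives (a). A monomial map takes toric compactifications to toric compactifications and flat forms to flat forms, which gives (c). Finally, inner automorphisms of $Q_S$ act trivially on the commutative residue field, so $\widehat\phi$ is inner only if $\phi=\mathrm{id}$. \qed

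\begin{cor}\label{cor:transc}
If $S$ is integral and $\nu$ is transcendental, then the group $\Aut(K_S)$ embeds in the group of outer $\C$-algebra automorphisms of $\F_{\nu,S}$.
\end{cor}

\begin{proof}
Choose an embedding of abstract fields $\C((\hbar))\to\C$ with $e^{\hbar/2}\mapsto\nu$, and extend scalars in Theorem I. Extend the $\hbar$-adic valuation to $\C$, and then to $\F_{\nu,S}$ by taking the minimum over the coefficients. The associated graded ring is commutative. Hence an inner automorphism changes each $x_i$ by an element of positive valuation, and $\widehat\phi$ has this property only for $\phi=\mathrm{id}$.
\end{proof}

\section{The \texorpdfstring{$q$}{q}-difference Noether problem for finite groups}

We now prove Theorem II. The elements of $G$ acting trivially on $M$ form a normal subgroup. Its invariants, in both the commutative and the quantum torus, are spanned by the $x^m$ with $m$ in a sublattice of finite index. Passing to this sublattice, we may assume that $G$ acts faithfully on $M$. Since $H^1(G,T)$ is killed by $|G|$, we may also rescale the $x_i$ so that all the characters $\chi$ occurring in $G$ have order dividing $|G|$.

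\subsection{The formal case}

\begin{prp}\label{prp:formal}
If $K_S^G\simeq K_{S'}$ as Poisson fields, then $Q_S^G\simeq Q_{S'}$ over $\C((\hbar))$.
\end{prp}

\begin{proof}
Let $Y=\bar T/G$, and let $Y'$ be a smooth projective toric variety for $K_{S'}$. Take $f:X\to Y$ and $f':X'\to Y'$ as in Proposition~\ref{prp:common}, with $X$ terminal. Every $c$ is adapted to $f'$. By Proposition~\ref{prp:rational} it is enough to find $c$ adapted to $f$.

Let $Z$ be a component of $Y\setminus Y^\nc$ of codimension $2$. By Lemma~\ref{lem:inertia} and the equivariant Darboux theorem, $Z\not\subset D_Y$, and $Y$ looks like $\C^2/\mu_m\times\C^{2n-2}$ near a general point of $Z$. Over the two-dimensional local ring of $Y$ at $Z$, the scheme $X$ is regular, because $X$ is terminal. It is also crepant, because $\omega^n$ has no zeros on $X$. So it is the minimal resolution, which is obtained by repeatedly blowing up the singular locus. Hence $f$ has the required form near a general point of $Z$.

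Give the exceptional divisors over $Z$ the coefficients $c_j$ of Lemma~\ref{lem:mckay}. Monodromy along $Z$ can at most reverse the chain, and $c_j=c_{m-j}$, so this is well defined. The sum over all $Z$ is adapted to $f$.
\end{proof}

\subsection{Specialization}
Assume (a) or (c) of Theorem II. We shall deduce both (a) and (b), which proves the theorem, since (b) implies (c). The passage to roots of unity is analogous to the reductions modulo $p$ in \cite{Pr,Ti}.

Let $A$ be the quantum torus for $S$ over $\bar\Q[\nu^{\pm1}]$, with $\nu$ an indeterminate. The algebra $A^G$ has finitely many generators $a_k$ over $\bar\Q[\nu^{\pm1}]$ \cite{MS}, and its formation commutes with base change. By Proposition~\ref{prp:formal}, or by (c), there are a field $\Bbbk\supset\bar\Q(\nu)$ and nonzero elements $Y_1,\ldots,Y_{2n}\in\Frac(A_\Bbbk^G)$ such that
\begin{equation}\label{eq:spread}
Y_iY_j=\nu^{2s'_{ij}}Y_jY_i,\qquad a_k=P_k(Y)\,P'_k(Y)^{-1},
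\end{equation}
where $P_k,P'_k$ are polynomials over $\Bbbk$.

Write each $Y_i$ as a fraction of elements of $A_\Bbbk^G$. By the calculus of Ore fractions, \eqref{eq:spread} follows from finitely many identities in $A_\Bbbk$ and the invertibility of finitely many nonzero elements of $A_\Bbbk$. We include among these the numerators and denominators of the $Y_i$. Let $R\subset\Bbbk$ be a finitely generated $\bar\Q[\nu^{\pm1}]$-algebra containing all the nonzero coefficients that occur, and their inverses. After localizing, we may assume that $R$ is smooth over $\bar\Q[\nu^{\pm1}]$.

For every $\zeta\in\C^\times$ outside a finite set of algebraic numbers, there is then a $\bar\Q$-algebra homomorphism $R\to\C[[\epsilon]]$ with $\nu\mapsto\zeta e^\epsilon$. It gives $G$-invariant units $Y_i$ of the $\epsilon$-adic valuation ring of $\Frac(A_{\C[[\epsilon]]})$ which satisfy \eqref{eq:spread}, with each $P'_k(Y)$ a unit. Their residues $\bar Y_i$ generate the skew field $\F_{\zeta,S}^G$.

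If $\zeta$ is not a root of unity, the quantum torus for $(\zeta,S')$ is simple. So $x_i\mapsto\bar Y_i$ defines an isomorphism $\F_{\zeta,S'}\simeq\F_{\zeta,S}^G$. This proves (b).

Now let $\zeta$ have large finite order $N\equiv1\pmod{2|G|\det S}$. The skew field $\F_{\zeta,S}$ has dimension $N^{2n}$ over its centre $C=\C(x_1^N,\ldots,x_{2n}^N)$. Taking commutators of lifts, dividing by $2N^2\epsilon$ and reducing modulo $\epsilon$ defines a Poisson bracket on $C$. For this bracket, $x^m\mapsto x^{Nm}$ is a $G$-equivariant Poisson isomorphism $K_S\to C$.

As $G$ acts faithfully on $C$, Galois descent shows that $\F_{\zeta,S}^G$ has centre $C^G$ and has dimension $N^{2n}$ over it. The elements $\bar Y_i^N$ commute with all $\bar Y_j$, so they generate a subfield $C'\subset C^G$. The $C'$-span of the $N^{2n}$ monomials in the $\bar Y_i$ with exponents in $[0,N-1]$ is a finite-dimensional domain. It is therefore a skew field, and equals $\F_{\zeta,S}^G$. Comparing dimensions gives $C'=C^G$. By \eqref{eq:spread}, $\{\bar Y_i^N,\bar Y_j^N\}=s'_{ij}\bar Y_i^N\bar Y_j^N$. Hence $K_S^G\simeq C^G\simeq K_{S'}$, which is (a). \qed

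\section{Appendix}

\subsection{Proof of Proposition~\ref{prp:codim4}}
Call a point \emph{good} if it has a neighbourhood as in the proposition. It is enough to show that a general point $x$ of any irreducible subvariety $Z\subset X$ of codimension $\le3$ is good, for then the Zariski closure of the other points has codimension $\ge4$.

The point $x$ is good if it has a neighbourhood $W$ with a finite cover, \'etale in codimension one, by a Stein manifold on which $D=D_X$ pulls back to a normal crossing divisor. Indeed, such a cover is \'etale over $W\cap X^\nc$, and a connection upstairs can be averaged over the sheets.

\smallskip\noindent\textbf{The case $Z\not\subset D$.}
By (F4), $X\setminus D$ has symplectic singularities. By \cite[Thm.~2.3]{Kal}, it has a finite stratification by smooth symplectic subvarieties, and is formally at each point the product of the stratum and a transversal symplectic singularity. The stratum of $x$ has even codimension, hence codimension $0$ or $2$. So at $x$ the variety $X$ is smooth, or is the product of a du Val singularity and a manifold. Thus $x$ is good.

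\smallskip
Now let $Z$ lie in a component $D_1$ of $D$. Replace a Zariski neighbourhood of $x$ by the index one cover of $D_1$, and $Z$ by a component of its preimage. This cover is \'etale over the snc locus, and its lc centres map onto lc centres \cite[5.20]{KM}. So the pair remains dlt, and now $D_1=\{t=0\}$ is Cartier. Two components of the new $D_1$ cannot meet, since they would meet along an lc centre, generically over the snc locus. Hence $D_1$ is normal. By adjunction, $(D_1,(D-D_1)|_{D_1})$ is dlt, with reduced boundary and Cartier log canonical class.

\smallskip\noindent\textbf{The case where $Z$ lies in a second component of $D$.}
The codimension of $Z$ in $D_1$ is at most $2$. By (F2) the pair on $D_1$ is snc at $x$. Since $D_1$ is Cartier, $(X,D)$ is snc at $x$, and $x$ is good.

\smallskip\noindent\textbf{The case where $Z$ lies in no other component.}
Now $D_1$ is klt near $x$, so by (F4) it has a quotient singularity at $x$. The residue $\alpha$ of $\omega$ is a closed $1$-form on the smooth locus of $D_1$. Integrating on a smooth local cover and averaging, we get $\alpha=dh$ with $h$ holomorphic near $x$. Extend $h$ to $X$.

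Along the smooth locus of $D_1$, contraction with $\omega$ takes $t\,\partial/\partial t$ to $\alpha$. Therefore $\{h,\cdot\}\equiv\pm t\,\partial/\partial t$ modulo $t\T$. It follows that $\xi=t^{-1}\{h,\cdot\}$ is a holomorphic vector field on a big open subset, hence near $x$ by normality, and that $\xi(t)=\pm1$ on $D_1$. The flow of $\xi$ identifies the germ of $(X,D)$ at $x$ with a germ of $(D_1\times\C,D_1\times0)$, see \cite{Ro}. The smooth local cover of $D_1$ now gives the required cover. \qed

\subsection{Proof of Lemma~\ref{lem:mckay}}
This is a version, for Fedosov forms, of the known quantization of the resolution of a Kleinian singularity, cf.\ \cite{Bo}.

Let $u,v$ be coordinates on $\C^2$ which diagonalize $\mu_m$, with $\{u,v\}=1$, and put $h=uv/m$. The surface $\Sigma_m$ is covered by planes $U_1,\ldots,U_m$ with coordinates
\[a_j=u^mh^{1-j},\qquad b_j=u^{-m}h^j,\qquad\{a_j,b_j\}=1,\quad a_jb_j=h,\quad b_ja_{j+1}=1.\]
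On $U_j$ the curves $E_j$ and $E_{j-1}$ are given by $a_j=0$ and $b_j=0$. Let $F_j$ be the flat form of $U_j$ plus $\eta_j=c_j\,d\log a_j+c_{j-1}\,d\log b_j$, where $c_0=c_m=0$. Let $F$ be the flat form of $(\C^2\setminus0)/\mu_m$.

The torus $(\C^\times)^2$ scales $u$ and $v$, and we let it scale $\hbar$ as it scales $h$. All our forms are invariant. Choose invariant morphisms between $F_j$ and $F_{j+1}$ on $U_j\cap U_{j+1}$. All other intersections of charts equal $\{h\ne0\}$, and there we use the composites. This defines a $c$-quantization $\A$ of $\Sigma_m$.

Let $\xi=\{\cdot,h\}$, let $L_\xi$ be the Lie derivative, and let $F_{j,\xi}$ be the covariant derivative along $\xi$. The difference $F_{j,\xi}-L_\xi$ is a section of $\g$, and invariant morphisms act on it by conjugation. If $y,y'$ are the fibre coordinates corresponding to $a_j,b_j$, then $\tau=(y'da_j-y\,db_j)/\hbar$ and $L_\xi=\xi-yy'/\hbar$. Hence
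\[\widehat h:=h+\hbar(F_{j,\xi}-L_\xi)=(a_j+y)(b_j+y')+\hbar\,\eta_j(\xi).\]
So $\widehat h$ is a global section of $\A$, with symbol $h+\hbar(c_j-c_{j-1})$ on $U_j$. The same construction for $F$ gives the section with symbol $h$.

Let $\widehat a_j,\widehat b_j\in\A(U_j)$ have symbols $a_j,b_j$. Then
\[\widehat a_j\widehat b_j=\widehat h+\hbar\lambda_j,\qquad\lambda_j=\tfrac12-c_j+c_{j-1}=\frac{2j-1}{2m}.\]
By invariance, the symbol of $\widehat a_{j+1}$ with respect to $F_j$ has the form $b_j^{-1}\sum_k\gamma_k(\hbar/h)^k$, with $\gamma_k\in\C$ and $\gamma_0=1$. It is holomorphic along $a_j=0$, so $\gamma_k=0$ for $k>0$. Thus $\widehat b_j\widehat a_{j+1}=1$, and
\begin{equation}\label{eq:gwa}
\widehat a_1\widehat b_m=\prod_{j=1}^m(\widehat h+\hbar\lambda_j).
\end{equation}
In the Weyl algebra $u\star v=mh+\hbar/2$ and $u\star h=(h+\hbar/m)\star u$. It follows that $u^m$, $(v/m)^m$ and $h$ satisfy the same relation \eqref{eq:gwa} as $\widehat a_1$, $\widehat b_m$ and $\widehat h$.

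Choose invariant morphisms $F_1\to F$ on $\{u\ne0\}$ and $F_m\to F$ on $\{v\ne0\}$. Both send $\widehat h$ to $h$. By the argument just used, the first sends $\widehat a_1$ to $u^m$ and the second sends $\widehat b_m$ to $(v/m)^m$. By \eqref{eq:gwa}, the first also sends $\widehat b_m$ to $(v/m)^m$. So on $\{uv\ne0\}$ they differ by an element of $1+\hbar\A_F$ commuting with $h$ and $v^m$. Its first nonconstant coefficient would Poisson commute with two independent functions, so this element is a constant. After rescaling, the two morphisms glue to the required isomorphism. \qed

\end{document}
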